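\documentclass[11pt]{article}

\usepackage{hyperref,fullpage,amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}{Definition}
\newtheorem{Fact}{Fact}

\newcommand\h{\mathcal{H}}
\newcommand\en{\mathcal{E}}
\newcommand\ket[1]{| #1 \rangle}
\newcommand\bra[1]{\langle #1 |}
\newcommand\qip[2]{\langle #1 | #2 \rangle}
\newcommand\Q{\mathsf{Q}}
\newcommand\sL{\mathsf{L}}
\newcommand\sM{\mathsf{M}}
\newcommand\sR{\mathsf{R}}
\newcommand\hr{{\triangleright}}
\newcommand\hl{{\triangleleft}}
\newcommand\hs{{\ast}}

\begin{document}

\begin{titlepage}

\title{\bf Time complexity of approximating ground energies on lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\thispagestyle{empty}

\begin{abstract}
We determine how long it takes to approximate the ground energy of a quantum Hamiltonian on a $D$-dimensional lattice to within $\epsilon$ per site. The standard approximation scheme spends time $2^{O(\epsilon^{-D})}$ per site. When $D\ge2$, we reduce this to $2^{\tilde O(\epsilon^{-(D-1)})}$, which is essentially the cost for classical spins. When $D=1$, we reduce it to $2^{\tilde O(\epsilon^{-1/2})}$. The algorithm is classical and randomized, and it assumes neither a spectral gap nor an area law. We also show that, under the Exponential Time Hypothesis, both exponents are optimal up to logarithmic factors. One step of our algorithm resembles the description of correlation complexity by Schmidt rank, due to Jain, Shi, Wei and Zhang (2012), with energy in place of fidelity.
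\end{abstract}

\end{titlepage}

\pagestyle{plain}
\pagenumbering{arabic}

\section{Introduction}

Consider $n=s^D$ sites, arranged as the cube $\{1,\dots,s\}^D$, each of dimension at most $d$. A \emph{lattice Hamiltonian} is an operator $H=\sum_x h_x$, where $h_x$ is Hermitian, has norm at most $1$, and acts on the sites in $x+\{0,1\}^D$. Every bounded finite-range interaction takes this form after grouping sites and rescaling. We treat $D$ and $d$ as constants. The \emph{ground energy} $E_0(H)$ is the least eigenvalue of $H$, and the task is to compute it to within $\epsilon n$.

The standard scheme cuts the lattice into cubes of side $O(1/\epsilon)$ and diagonalizes each cube; see Bansal, Bravyi and Terhal \cite{BBT09}, and \cite{BH16,Ber23} for more general graphs. It takes time $n\cdot2^{O(\epsilon^{-D})}$. If $H$ is \emph{classical}, that is, diagonal in the computational basis, dynamic programming inside each cube lowers this to $n\cdot 2^{O(\epsilon^{-(D-1)})}$. The reason is that a region matters to the rest of the system only through its boundary spins. A quantum ground state can have entanglement proportional to the volume of the region, so this reasoning does not carry over.

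Faster algorithms are known under extra assumptions. They exist for gapped chains \cite{AKLV13,LVV15}, for chains with few low-energy states \cite{ALVV17}, for chains that obey an area law \cite{Hua15}, and for locally gapped frustration-free systems in two dimensions \cite{Abr20,AAG22}. Kuwahara, Alhambra and Anshu \cite{KAA21} showed that the Gibbs state of any chain has a description of size subexponential in the inverse temperature $\beta$. Their algorithm, however, takes time exponential in $\beta$, and our task corresponds to $\beta\approx1/\epsilon$. To our knowledge, the power $\epsilon^{-D}$ has not been improved for general Hamiltonians in any dimension.

A related notion is \emph{correlation complexity}. This is the size $\Q$ of the smallest shared seed from which two parties can produce a given state by local operations. Jain, Shi, Wei and Zhang \cite{JSWZ12} proved that $\Q$ is the logarithm of the least Schmidt rank of a purification. Their proof replaces each party's system by a small seed register together with a local isometry. When some loss of fidelity is allowed, they obtain the best isometries by truncating the Schmidt decomposition of the target. We make a similar replacement for regions of the lattice. Two things differ: the loss is measured in energy, and the isometry must be found without knowing the target.

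\subsection*{Our results}

Throughout, let
\[
\kappa=\max\{1/2,\ D-1\}.
\]

\begin{Thm}\label{res:alg}
There is a randomized classical algorithm that takes a lattice Hamiltonian $H$ and $0<\epsilon\le1/2$, and runs in time
\[
n(\log n)^{O(1)}\cdot\exp\!\big(O(\epsilon^{-\kappa}\log^5(1/\epsilon))\big).
\]
With probability at least $2/3$ it outputs a number within $\epsilon n$ of $E_0(H)$, and a tree tensor network state of energy at most $E_0(H)+\epsilon n$.
\end{Thm}

On the square lattice the exponent thus drops from $1/\epsilon^2$ to $\tilde O(1/\epsilon)$, where $\tilde O$ hides logarithmic factors. On a line it drops from $1/\epsilon$ to $\tilde O(1/\sqrt\epsilon)$. Applied to one cube of side $O(1/\epsilon)$, the theorem also gives the infinite-volume ground energy density of any translation-invariant model.

Our second result is that $\kappa$ is the right exponent.

\begin{Thm}\label{res:hard}
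Assume the Exponential Time Hypothesis for randomized algorithms. For every $D\ge1$ there are constants $d$ and $C$ such that no bounded-error algorithm computes $E_0(H)$ to within $\epsilon n$, for all lattice Hamiltonians $H$ and all $\epsilon$, in time
\[
n^{O(1)}\cdot\exp\!\big(\epsilon^{-\kappa}/\log^C(1/\epsilon)\big).
\]
For $D\ge2$ this holds already for classical Hamiltonians.
\end{Thm}

The case $D\ge2$ follows Marx's method for planar approximation schemes \cite{Mar07}. The case $D=1$ needs a quantum construction, since classical chains are solvable in polynomial time. The QMA-hardness of chains \cite{AGIK09} loses too large a polynomial in the precision to give the exponent $1/2$. We instead let about $n/\log n$ labels diffuse along the chain at once. The resulting energy scale, roughly $n^{-2}$ per label, is also the scale of the gap in the highly entangled chains of Anshu, Balasubramanian, Haferkamp, Harrow and Tan \cite{ABHHT26}.

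The algorithm rests on a statement about a single cut.

\begin{Def}\label{def:layered}
A Hamiltonian on $\h_0\otimes\h_1\otimes\cdots\otimes\h_{\ell+1}$ is \emph{$(\ell,b)$-layered} if it has the form
\[
H=G+V_1+\dots+V_\ell+G',
\]
where $G$ is Hermitian on $\h_0\otimes\h_1$, $G'$ is Hermitian on $\h_{\ell+1}$, and the following holds for $1\le j\le\ell$. The space $\h_j$ consists of at most $b$ sites. The operator $V_j$ is a sum of at most $b$ Hermitian terms of norm at most $1$. Each of these acts on $\h_j\otimes\h_{j+1}$ and involves at most $2^D$ sites of $\h_j$.
\end{Def}

The two end spaces $\h_0$ and $\h_{\ell+1}$ are arbitrary.

\begin{Thm}\label{res:compress}
There is a constant $C\ge1$ with the following property. Let $H$ be $(\ell,b)$-layered, with $0\le H\le W$ and $W\ge b\ell$. Let $N=\dim\h_0$, let $1\le\theta\le\ell$, and let $K\ge2$ be an integer. Put
\[
\mu=\ln\big(KW\ln(3N)\big),\qquad \Gamma=C\mu\Big(b\ell+\frac{\ln N+\mu}{\theta}\Big).
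\]
A randomized procedure, which uses $(Ne^\Gamma)^{O(1)}$ arithmetic operations and never accesses $\h_{\ell+1}$, finds a subspace $U\subseteq\h_0$ with $\dim U\le e^\Gamma$. With probability at least $1-1/K$, the space $U\otimes\h_1\otimes\cdots\otimes\h_{\ell+1}$ contains a state of energy at most $E_0(H)+2\theta^2b/\ell$.
\end{Thm}

Take $\theta$ to be a large multiple of $\mu$. A region can then be replaced by a register with a small fraction of its qubits, plus $\tilde O(b\ell)$ more, at an energy cost of $\tilde O(b/\ell)$. We apply this to nested cubes. A cube of side $L$ has $b\approx L^{D-1}$, and we use $\ell\approx1/(\epsilon L)$ layers, so that \emph{larger cubes get thinner shells}. Each scale then costs about $\epsilon$ per site and needs about $L^{D-2}/\epsilon$ qubits. The maximum of this quantity over $\epsilon^{-1/2}\le L\le\epsilon^{-1}$ is $\epsilon^{-\kappa}$.

Two ingredients come from work on gapped chains. Arad, Kitaev, Landau and Vazirani \cite{AKLV13} bounded the Schmidt rank of a Chebyshev filter by finding a rarely used cut and interpolating in formal variables. Arad, Landau, Vazirani and Vidick \cite{ALVV17} combined random subspaces with such filters in a tree of merges. What we add is a filter step that needs no gap and can be applied to an already compressed Hamiltonian, together with the scale-dependent choice of $\ell$.

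Section~\ref{sec:pre} collects notation and the results we quote. Theorem~\ref{res:compress} is proved in Section~\ref{sec:compress}, Theorem~\ref{res:alg} in Section~\ref{sec:alg}, and Theorem~\ref{res:hard} in Section~\ref{sec:hard}.

\section{Preliminaries}\label{sec:pre}

\subsection*{Matrix theory}

We write $[k]$ for $\{1,\dots,k\}$ and $\|\cdot\|$ for the Euclidean and operator norms. The Chebyshev polynomials are defined by $T_0=1$, $T_1(y)=y$ and $T_{k+1}=2yT_k-T_{k-1}$.

\begin{Fact}\label{fact:cheb}
We have $|T_k(y)|\le1$ for $y\in[-1,1]$, and $T_k(e^x)\ge\frac12e^{k\sqrt{2x}}$ for $x\ge0$. For every square matrix $X$, $\|T_k(X)\|\le(2\|X\|+1)^k$.
\end{Fact}

The second claim follows from $T_k(\cosh u)=\cosh ku$ and $\cosh u\le e^{u^2/2}$. The third follows from the recurrence. We also need Cauchy's estimate.

\begin{Fact}\label{fact:cauchy}
Let $F(z)=\sum_mF_mz_1^{m_1}\cdots z_\ell^{m_\ell}$ be a polynomial with matrix coefficients. If $\|F(z)\|\le B$ whenever $|z_1|=\dots=|z_\ell|=2$, then $\|F_m\|\le B\,2^{-(m_1+\dots+m_\ell)}$.
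\end{Fact}

\subsection*{Complexity theory}

The Exponential Time Hypothesis for randomized algorithms says that no bounded-error algorithm decides 3SAT in time $2^{o(m)}$. By the sparsification lemma \cite{IPZ01}, we may take $m$ to be the number of clauses.

A \emph{constraint graph} is a simple graph with an alphabet $\Sigma$ and, for every edge, a set of allowed pairs of symbols. The next fact is the quasilinear PCP theorem, in its standard bounded-degree form.

\begin{Fact}[Dinur \cite{Din07}, Ben-Sasson and Sudan \cite{BS08}]\label{fact:pcp}
There are constants $\gamma>0$ and $\delta$, a fixed alphabet $\Sigma$, and a polynomial-time map from 3CNF formulas with $m$ clauses to constraint graphs with $\nu\le m\log^{O(1)}m$ vertices and degree at most $\delta$, with the following property. A satisfiable formula is mapped to a satisfiable graph. An unsatisfiable formula is mapped to a graph in which every assignment violates at least $\gamma\nu$ edges.
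\end{Fact}

We call these the \emph{yes} and \emph{no} cases. Adding $O(\nu)$ isolated vertices, or duplicating symbols, changes only the constants.

\begin{Fact}[see Alon, Chung and Graham \cite{ACG94}]\label{fact:route}
For fixed $k$, every permutation of the grid $[L]^k$ is a product of $O(L)$ rounds, each consisting of disjoint transpositions of adjacent points. The rounds can be found in polynomial time.
\end{Fact}

\subsection*{Quantum computing}

The Schmidt rank of $\ket\phi\in\h_A\otimes\h_B$ is the least dimension of a subspace $U\subseteq\h_A$ with $\ket\phi\in U\otimes\h_B$.

\begin{Fact}[\cite{JSWZ12}]\label{fact:seed}
If the pure state $\ket\phi$ has Schmidt rank $r$, then $\Q(\ket\phi\bra\phi)=\lceil\log_2r\rceil$. The state is obtained from a seed in $\mathbb C^r\otimes\mathbb C^r$ by local isometries.
\end{Fact}

Let $J$ be the inclusion of a subspace. The \emph{compression} of an operator $X$ to the subspace is $J^\dag XJ$. The ground energy of $J^\dag HJ$ is the least energy of a state in the subspace. A \emph{matrix unit} on a set of sites is an operator $\ket y\bra{y'}$, where $y$ and $y'$ are computational basis states of those sites.

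The following lemma lets one party start from a guess that does not depend on the target.

\begin{Lem}\label{lem:random}
Let $\ket\psi\in\h_A\otimes\h_B$ be a unit vector. Let $\ket{e_1},\dots,\ket{e_N}$ be an orthogonal basis of $\h_A$ with norms in $[1,2]$. Let $\ket v=\sum_ig_i\ket{e_i}$, where the $g_i$ are independent and uniform in $[K]$. There is a unit vector $\ket\chi\in\h_B$ such that, with probability at least $1-1/K$,
\[
\big|\bra\psi(\ket v\otimes\ket\chi)\big|\ge\frac{\|v\|}{4KN}.
\]
\end{Lem}

\begin{proof}
Write $\ket\psi=\sum_i\|e_i\|^{-1}\ket{e_i}\otimes\ket{\psi_i}$. Choose $i$ with $\|\psi_i\|\ge N^{-1/2}$ and let $\ket\chi=\ket{\psi_i}/\|\psi_i\|$. The inner product is a linear function of $g_1,\dots,g_N$, and the coefficient of $g_i$ has modulus at least $N^{-1/2}$. Once the other variables are fixed, at most one value of $g_i$ makes the modulus of the inner product smaller than $\frac12N^{-1/2}$. Since $\|v\|\le2K\sqrt N$, the claim follows.
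\end{proof}

\section{Correlation complexity of reaching low energy}\label{sec:compress}

This section is devoted to Theorem~\ref{res:compress}, whose notation we keep. Write $E_0=E_0(H)$ and set
\[
\Delta=\frac{\theta^2b}{\ell},\qquad r=\Big\lceil\frac W{b\ell}\Big\rceil,\qquad k=\Big\lceil\frac\ell\theta\ln(24KNW^2)\Big\rceil,\qquad q=rk,\qquad M=\Big\lceil\frac{12k}\ell\Big\rceil .
\]
The hypotheses give
\begin{equation}\label{eq:ranges}
\frac1W\le\Delta\le b\ell,\qquad \frac1{b\ell}\le\frac rW\le\frac2{b\ell}.
\end{equation}
For $z\in\mathbb C^\ell$ define
\[
H(z)=G+\sum_{j=1}^\ell z_jV_j+G',\qquad G_j(z)=G+\sum_{i<j}z_iV_i .
\]
Note that $G_j(z)$ acts on $\h_0\otimes\cdots\otimes\h_j$. For each term of $V_j$, take all matrix units on the sites of $\h_j$ that it involves, and let $\mathcal O_j$ be the set of all these operators. Then $|\mathcal O_j|=O(b)$, and $V_j$ is a sum of products $O\otimes O'$ with $O\in\mathcal O_j$ and $O'$ acting on $\h_{j+1}$.

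The procedure draws $\ket v\in\h_0$ as in Lemma~\ref{lem:random}. It outputs the span $U$ of the vectors
\begin{equation}\label{eq:words}
(I\otimes\bra{y'})\;G_j(z)^{a_0}\,O_1\,G_j(z)^{a_1}\cdots O_t\,G_j(z)^{a_t}\;(\ket v\otimes\ket y).
\end{equation}
Here $j\in[\ell]$, $0\le t\le M$, $O_1,\dots,O_t\in\mathcal O_j$, all $z_i$ and $a_i$ range over $\{0,\dots,q\}$, and $y,y'$ range over the computational basis of $\h_1\otimes\cdots\otimes\h_j$. Neither $E_0$ nor any operator on $\h_{\ell+1}$ is used.

We first describe a class of operators that this subspace can absorb.

\begin{Lem}\label{lem:span}
Let $f$ be a univariate polynomial of degree at most $q$, and expand $f(H(z))=\sum_mF_mz_1^{m_1}\cdots z_\ell^{m_\ell}$. If $m_j\le M$ for some $j$, then for every $\ket\chi\in\h_1\otimes\cdots\otimes\h_{\ell+1}$,
\[
F_m(\ket v\otimes\ket\chi)\in U\otimes\h_1\otimes\cdots\otimes\h_{\ell+1}.
\]
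\end{Lem}

\begin{proof}
The degree of $f(H(z))$ in each variable is at most $q$. Apply Lagrange interpolation in the variables other than $z_j$. It expresses $F_m$ as a linear combination of the coefficients of $z_j^{m_j}$ in the powers $H(z)^a$, where $a\le q$ and the other variables are fixed to values in $\{0,\dots,q\}$.

Write $H(z)=G_j(z)+z_jV_j+G_j'(z)$, where $G'_j(z)$ acts on $\h_{j+1}\otimes\cdots\otimes\h_{\ell+1}$. Each of the coefficients above is a sum of words in $G_j(z)$, $G_j'(z)$ and $V_j$, with exactly $m_j$ letters $V_j$. Expand each $V_j$ into products $O\otimes O'$. Every word becomes a sum of tensor products across the cut between $\h_j$ and $\h_{j+1}$. The left factor of each product is an operator of the form appearing in \eqref{eq:words}, with $t=m_j$. Expanding the input and the output in the computational basis of $\h_1\otimes\cdots\otimes\h_j$ finishes the proof.
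\end{proof}

Next we show that the class contains a good energy filter. Let $\ket\psi$ be a unit ground vector of $H$, and let $\Pi$ be the projector onto the eigenvalues of $H$ above $E_0+\Delta$.

\begin{Lem}\label{lem:filter}
There is a real polynomial $f$ of degree $q$ with
\[
f(E_0)\ge12KNW^2,\qquad \|\Pi f(H)\|\le1,\qquad \|f(H)-\tilde F\|\le1,
\]
where $\tilde F$ is the sum of those coefficients $F_m$ of $f(H(z))$ that have $\min_jm_j\le M$.
\end{Lem}

\begin{proof}
Define
\[
Y(E)=e^{\Delta/(b\ell)}\Big(1-\frac{E-E_0}W\Big)^r,\qquad f(E)=T_k(Y(E)).
\]
Since $\sqrt{\Delta/(b\ell)}=\theta/\ell$, Fact~\ref{fact:cheb} gives $f(E_0)\ge\frac12e^{k\theta/\ell}\ge12KNW^2$. If $E_0+\Delta<E\le W$, then $0\le Y(E)\le e^{\Delta/(b\ell)-r\Delta/W}\le1$ by \eqref{eq:ranges}. This gives the second claim.

For the third, let $|z_j|=2$ for all $j$. Then $\|H(z)-H\|\le3b\ell$, while $\|I-(H-E_0)/W\|\le1$. By \eqref{eq:ranges},
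\[
\|Y(H(z))\|\le e\,(1+3b\ell/W)^r\le e^7 .
\]
Hence $\|f(H(z))\|\le(2e^7+1)^k\le2^{12k}$. The difference $f(H)-\tilde F$ is the sum of those $F_m$ with $m_j>M$ for every $j$. By Fact~\ref{fact:cauchy} its norm is at most
\[
2^{12k}\Big(\sum_{i>M}2^{-i}\Big)^\ell=2^{12k-M\ell}\le1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:compress}]
The number of vectors in \eqref{eq:words} is at most
\[
\ell\,(M+1)\,(q+1)^{\ell+M+1}\,O(b)^M\,d^{2b\ell}.
\]
We have $\ln(q+1)=O(\mu)$, $\ln b\le\mu$ and $M=O(1+(\ln N+\mu)/\theta)$. So this number is at most $e^\Gamma$ if $C$ is large enough. Each vector is computed by multiplying matrices of order at most $Nd^{b\ell}$, which gives the bound on the number of operations.

Suppose that the event of Lemma~\ref{lem:random} occurs for $\ket\psi$, with $\h_A=\h_0$. Let $\ket\xi=\ket v\otimes\ket\chi/\|v\|$ and $\ket\phi=\tilde F\ket\xi$. By Lemma~\ref{lem:span}, $\ket\phi$ lies in $U\otimes\h_1\otimes\cdots\otimes\h_{\ell+1}$. By Lemma~\ref{lem:filter},
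\[
\|\phi\|\ge|\qip\psi\phi|\ge f(E_0)\,|\qip\psi\xi|-1\ge3W^2-1\ge2W,\qquad \|\Pi\phi\|\le2 .
\]
Therefore
\[
\frac{\bra\phi H\ket\phi}{\qip\phi\phi}\le E_0+\Delta+W\,\frac{\|\Pi\phi\|^2}{\|\phi\|^2}\le E_0+\Delta+\frac1W\le E_0+2\Delta .\qedhere
\]
\end{proof}

By Fact~\ref{fact:seed}, the low-energy state just found has correlation complexity $O(\Gamma)$ between $\h_0$ and the rest. The space $U$ is the seed register on the side of $\h_0$, and its inclusion into $\h_0$ is the local isometry.

\section{Time complexity of approximating the ground energy}\label{sec:alg}

We now turn to Theorem~\ref{res:alg}. The main step is to handle a single cube of side $O(1/\epsilon)$.

\begin{Lem}\label{lem:cube}
Let $0<\eta\le1/2$ and $\lambda=\ln(1/\eta)$. Let $H$ be a lattice Hamiltonian on a cube whose side $L_*\le2/\eta$ is a power of two. Suppose that $0\le h_x\le1$ for all $x$, and that the entries of the $h_x$ are Gaussian rationals with $O(\lambda)$ bits. In time $\exp(O(\lambda^5\eta^{-\kappa}))$ one can compute a tree tensor network state and its energy. With probability at least $3/4$, this energy is at most $E_0(H)+\eta L_*^D$.
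\end{Lem}

\begin{proof}
Let $C$ be the constant of Theorem~\ref{res:compress}, and set
\[
c=2^{D+1}D,\quad W=cL_*^D,\quad K=4L_*^D,\quad \mu_*=\ln\!\big(KW\ln(3d^{L_*^D})\big),\quad\theta=2^{D+1}C\mu_* .
\]
Then $\mu_*=O(\lambda)$ and $\theta=O(\lambda)$. Let $R$ be the least power of four with
\begin{equation}\label{eq:R}
R\ge4c\,\theta^2(1+\log_2L_*)/\eta .
\end{equation}
Thus $R=O(\lambda^3/\eta)$. If $L_*<4\sqrt R$, the cube has $O(R^{D/2})=O(\lambda^3\eta^{-\kappa})$ sites and we diagonalize $H$ directly. Assume from now on that $L_*\ge4\sqrt R$.

\medskip\noindent\emph{Blocks.}
A \emph{block} is a dyadic subcube of side $L\ge4\sqrt R$. For a block $B$ of side $L$, put
\[
\ell=R/L,\qquad b=cL^{D-1}.
\]
The number $\ell$ is an integer with $\theta\le\ell\le L/16$, and so $b\ell\le W$. Let $\sigma$ be the maximum of $b\ell=cRL^{D-2}$ over all blocks. It is attained at $L=4\sqrt R$ if $D=1$, and at $L=L_*$ if $D\ge2$. In both cases
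\[
\sigma=O(\lambda^3\eta^{-\kappa}).
\]

The \emph{depth} of a site in $B$ is its distance from $\mathbb Z^D\setminus B$ in the maximum norm. The \emph{shell} of $B$ consists of the sites of depth $1,\dots,\ell$, and the \emph{core} consists of the deeper sites. There are at most $2DL^{D-1}$ sites of each positive depth, so the shell has at most $\sigma$ sites. Unless $B$ has the smallest side, it is divided into $2^D$ blocks, its \emph{children}. Their shells have thickness $2\ell$, so their cores lie inside the core of $B$.

\medskip\noindent\emph{The algorithm.}
We process the blocks in order of increasing side. At every moment the current space is a tensor product of untouched sites and of subspaces $U_{B'}$, one for the core of each maximal processed block $B'$. The current Hamiltonian $\hat H$ is the compression of $H$ to this space. It satisfies $0\le\hat H\le W$.

To process $B$, let $\h_0$ be the tensor product of the current registers inside its core. These are untouched sites and the spaces $U_{B'}$ of its children. For $j\in[\ell]$, let $\h_j$ consist of the sites of depth $\ell+1-j$. All of these are untouched. Let $\h_{\ell+1}$ consist of all registers outside $B$.

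The depths of the sites in the support of a term differ by at most one. Put the compressed terms that meet the core into $G$, and those that miss $B$ into $G'$. Put each remaining term into $V_j$, where $\h_j$ contains its deepest site. Every site belongs to at most $2^D$ terms, so $V_j$ has at most $b$ terms. Hence $\hat H$ is $(\ell,b)$-layered. We apply Theorem~\ref{res:compress}, with fresh randomness, and replace $\h_0$ by the resulting subspace $U_B$.

The last block is the whole cube. After it, the current space is $U_B$ tensored with one shell. We compute a state in this space whose energy is within $\eta L_*^D/2$ of $E_0(\hat H)$. This state and the inclusions of the spaces $U_B$ form the tree tensor network.

\medskip\noindent\emph{Energy.}
There are at most $L_*^D$ blocks, so all applications of Theorem~\ref{res:compress} succeed with probability at least $3/4$. A successful application to a block of side $L$ raises $E_0(\hat H)$ by at most
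\[
2\theta^2b/\ell=2c\theta^2L^D/R .
\]
There are $(L_*/L)^D$ blocks of side $L$, and at most $1+\log_2L_*$ values of $L$. By \eqref{eq:R}, the total increase is at most $\eta L_*^D/2$.

\medskip\noindent\emph{Dimensions.}
Let $A=4C\mu_*\sigma+16\sigma\ln d$. We show by induction that every application has $\Gamma\le A$, and hence $\ln\dim U_B\le A$. A smallest block has $L^D=16L^{D-1}\ell\le16\sigma$ sites. The core of any other block consists of $2^D$ child cores and at most $2^D\sigma$ sites from the shells of the children. In both cases
\[
\ln N\le2^DA+2^{D+4}\sigma\ln d .
\]
Since $\mu\le\mu_*\le\theta$, we obtain
\[
\Gamma\le2C\mu_*\sigma+2^{-D-1}\ln N\le2C\mu_*\sigma+A/2+8\sigma\ln d=A .
\]
All matrices in the algorithm therefore have order $\exp(O(\lambda\sigma))$.

\medskip\noindent\emph{Running time.}
We never write a vector of $U_B$ in the basis of the original sites. Instead we store an orthogonal basis of $U_B$ in the coordinates of $\h_0$. It is obtained by exact Gram--Schmidt elimination, and rescaled by powers of two so that all norms lie in $[1,2]$. For every term that meets the core, we also store the compressions to $U_B$ of all matrix units on the part of its support inside the core. A matrix unit on a union of disjoint sets is a tensor product of matrix units on these sets. So the data stored for the children determine $G$ and, once $U_B$ is known, the data for $B$.

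All numbers are Gaussian rationals. One level of the hierarchy takes $\exp(O(\lambda\sigma))$ arithmetic operations. It consists of sums, of products of at most $\exp(O(\lambda\sigma))$ matrices, and of Gram--Schmidt elimination, whose results are ratios of determinants. It therefore multiplies the bit length by at most $\exp(O(\lambda\sigma))$. There are $O(\lambda)$ levels, so the total time, including the final eigenvalue computation, is
\[
\exp(O(\lambda^2\sigma))=\exp(O(\lambda^5\eta^{-\kappa})).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:alg}]
Let $\eta$ be a small constant multiple of $\epsilon$. Round each term to a Hermitian matrix with $O(\log(1/\eta))$-bit entries, changing it by at most $\eta$ in norm. Then replace $h_x$ by $(h_x+2I)/4$. It now suffices to treat terms with $0\le h_x\le1$, to accuracy $O(\eta n)$.

Let $L_*$ be the least power of two that is at least $\min\{s,1/\eta\}$. Pad the lattice with sites of dimension one until its side is a multiple of $L_*$. The padded lattice has at most $2^Dn$ sites. Divide it into cubes of side $L_*$, and delete the terms that are not contained in one cube. At most $D\eta n$ terms are deleted, so every energy changes by at most $D\eta n$.

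Run Lemma~\ref{lem:cube} $O(\log n)$ times on each cube, and keep the state of least energy. With probability at least $2/3$, every cube is solved to within $\eta L_*^D$. The sum of the energies found is then within $(D+2^D)\eta n$ of the ground energy, and so is the energy of the product of the states found.
\end{proof}

\section{Optimality of the exponent}\label{sec:hard}

We derive Theorem~\ref{res:hard} from two reductions. Both start with a constraint graph on $\nu$ vertices, as in Fact~\ref{fact:pcp}. The first is classical.

\begin{Lem}\label{lem:high}
Let $D\ge2$. In polynomial time one can construct a classical lattice Hamiltonian on $O(\nu^{D/(D-1)})$ sites of constant dimension, with ground energy $0$ in the yes case and $\Omega(\nu)$ in the no case.
\end{Lem}

\begin{proof}
By padding, assume that $\nu=L^{D-1}$ with $L$ even. Split the edges greedily into at most $2\delta$ matchings. For each matching, choose a bijection from the vertices to $[L]^{D-1}$ that puts the ends of each of its edges on adjacent points. Fact~\ref{fact:route} joins these into a sequence of bijections $\pi_1,\dots,\pi_T$ with $T=O(L)$, in which every vertex moves by at most one step at a time.

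Let every site of $[L]^{D-1}\times[T]$ hold a symbol of $\Sigma$, and embed this box in a cube of side $O(L)$. The \emph{wire} of a vertex $v$ consists of the sites $(\pi_t(v),t)$. Charge one unit whenever consecutive sites of a wire differ. For every edge, choose a layer in which its two wires are adjacent, and charge one unit if the symbols there violate the edge. Each charge involves sites of one unit cube, and each unit cube receives $O(1)$ charges. A constant rescaling gives a lattice Hamiltonian.

A satisfying assignment gives total charge $0$. Conversely, take a configuration of total charge $E$ and read an assignment from the first layer. Each edge it violates is either charged itself, or has an end whose wire is not constant. So it violates at most $(1+\delta)E$ edges, and $E=\Omega(\nu)$ in the no case.
\end{proof}

For $D=1$ we first allow sites of growing dimension. Assume that the vertex set is $[\nu]$ and that $\nu$ and $|\Sigma|$ are powers of two. A \emph{label} is a pair $(u,\alpha)\in[\nu]\times\Sigma$. We identify the labels with the strings of $w=\log_2(\nu|\Sigma|)\ge2$ bits. Consider $\nu$ \emph{cells} in a row, each holding one label.

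Fix an assignment $a\in\Sigma^\nu$. Cell $v$ \emph{forbids} the label $(u,\alpha)$ in two cases: if $u=v$ and $\alpha\ne a_v$, or if $u$ is a neighbor of $v$ and the symbols $\alpha$ at $u$ and $a_v$ at $v$ violate their edge. This depends on $a$ only through $a_v$. Let $P_v$ be the projector onto the event that cell $v$ holds a label that it forbids. Let $S_e$ exchange the contents of cells $e$ and $e+1$. For a complex function $f$ on sequences of $\nu$ labels, define
\[
\en_a(f)=\sum_{e=1}^{\nu-1}\|f+S_ef\|^2+\sum_{v=1}^\nu\|P_vf\|^2 .
\]

\begin{Lem}\label{lem:labels}
In the yes case, $\en_a(f)=0$ for some $a$ and some $f\ne0$. In the no case, $\en_a(f)\ge\frac\gamma{4\delta\nu}\|f\|^2$ for all $a$ and $f$.
\end{Lem}

\begin{proof}
Call a label \emph{allowed} if no cell forbids it. A label $(u,\alpha)$ is allowed exactly when $\alpha=a_u$ and $a$ satisfies all edges at $u$. If $a$ is satisfying, there are $\nu$ allowed labels, and we take $f$ to be their antisymmetrized product.

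In the no case there are at most $(1-\gamma/\delta)\nu$ allowed labels. A \emph{line} is specified by a label $y$ and a sequence $y'$ of $\nu-1$ labels. It consists of the pairs $(x^i,i)$ for $i\in[\nu]$, where $x^i$ is obtained by inserting $y$ into $y'$ so that it occupies position $i$. Every pair $(x,i)$ lies on exactly one line. The sequences $x^i$ and $x^{i+1}$ differ by the exchange of cells $i$ and $i+1$. Hence $\en_a(f)$ is the sum, over all lines, of
\[
E=\sum_{i<\nu}|f(x^i)+f(x^{i+1})|^2+\sum_{i:\ \text{cell $i$ forbids }y}|f(x^i)|^2 .
\]

Call the line \emph{bad} if $y$ is not allowed or $y$ occurs in $y'$. On a bad line there is an $i$ such that cell $i$ forbids $y$, or such that $x^i=x^{i+1}$. In either case $|f(x^i)|^2\le E$. By the triangle and Cauchy--Schwarz inequalities, every $j$ then satisfies $|f(x^j)|\le\sqrt E+\sqrt{\nu E}$. So
\[
\sum_{j}|f(x^j)|^2\le4\nu^2E .
\]
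For a fixed $x$, the positions $i$ whose lines are not bad hold distinct allowed labels. Thus $(x,i)$ lies on a bad line for at least $\gamma\nu/\delta$ values of $i$. Summing over the bad lines gives $(\gamma\nu/\delta)\|f\|^2\le4\nu^2\en_a(f)$.
\end{proof}

It remains to simulate $\en_a$ with sites of constant dimension, losing only a power of $w$. We use clocks with a moving head, in the style of \cite{AGIK09}. There is one clock for each pair of neighboring cells, and locks keep overlapping clocks apart.

\begin{Lem}\label{lem:chain}
In polynomial time one can construct a one-dimensional lattice Hamiltonian on $O(\nu w)$ sites of constant dimension, with ground energy $0$ in the yes case and $\Omega(1/(\nu w^{12}))$ in the no case.
\end{Lem}

\begin{proof}
Each cell becomes $w$ consecutive sites. Every site carries a data bit, a lock letter, and a letter of each of the at most two clocks that cover it. The last site of cell $v$ also carries a symbol $a_v$, which no move will change. The data bits of a cell spell a label, from left to right in odd cells and from right to left in even cells. Thus reversing the $2w$ data bits of two neighboring cells exchanges their labels.

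\medskip\noindent\emph{Clocks.}
Clock $e$ covers the $2w$ sites of cells $e$ and $e+1$. Its valid words are
\[
(h,i,j):=\sL^{i-1}\,h\,\sM^{j-i}\,\sR^{2w-j},\qquad1\le i\le j\le2w,\quad h\in\{\hr,\hl,\hs\},
\]
where $h=\hs$ is permitted only if $i=j$. Its rewriting rules are
\[
\hr\sM\to\sL\hr,\qquad\sL\hr\to\hl\sR,\qquad\sL\hl\to\hl\sM,\qquad\hs\sR\to\sL\hs,
\]
together with $\hl\to\hr$ and $\hr\to\hs$ on its first site, and $\hs\to\hl$ on its last site. The rule $\hr\sM\to\sL\hr$ also swaps the data bits of its two sites.

For every valid word, exactly one rule gives another valid word. The valid words form a single cycle, of length $T=4w(w+1)$, in the following order. First come $(\hs,1,1),\dots,(\hs,2w,2w)$. Then, for $j=2w,\dots,1$ in turn, come
\[
(\hl,j,j),\dots,(\hl,1,j),\ (\hr,1,j),\dots,(\hr,j,j).
\]
The rightward pass for $j$ carries the first data bit to position $j$. One turn of the cycle therefore reverses the data.

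Call the clock \emph{idle} in the state $(\hs,w,w)$. Number the states $0,\dots,T-1$ starting there, and call the step from $T-1$ to $0$ the \emph{closing step}.

\medskip\noindent\emph{Locks.}
Cell $v$ \emph{watches} the $O(1)$ labels $(u,\alpha)$ in which $u$ is $v$ or a neighbor of $v$. These include all labels that it can forbid. The valid lock words of the cell are
\[
0^w,\qquad1^j0^{w-j},\qquad Z_1\cdots Z_j0^{w-j}\qquad(1\le j\le w).
\]
Here $Z_i$ is the set of watched labels that are consistent with the leftmost $i$ data bits of the cell. It is stored as a letter from a fixed alphabet, distinct from $0$ and $1$. For any data there are exactly $2w+1$ valid lock words. We regard them as $2w+1$ \emph{lock states}, which do not depend on the data.

The lock rules change a single letter from $0$ to a nonzero letter. They connect the lock states into a path, from $1^w$ through $0^w$ to the \emph{full scan} $Z_1\cdots Z_w$. Clock $e$ is \emph{enabled} if the last lock letter of cell $e$ is $1$ and the first lock letter of cell $e+1$ is $0$. Two consecutive clocks are never both enabled, and an enabled clock covers no letter $Z_i$.

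\medskip\noindent\emph{The Hamiltonian.}
A basis string is \emph{legal} if all its clock and lock words are valid and every clock is idle or enabled. This is a conjunction of constraints on single sites and on pairs of adjacent sites. For clock words, the constraints fix which letters may be adjacent, first and last. For lock words, note that $Z_i$ is determined by $Z_{i-1}$ and the $i$-th data bit. Whether clock $e$ is idle or enabled can be read from the last site of cell $e$ and the first site of cell $e+1$.

The Hamiltonian $H$ has three kinds of positive semidefinite terms.
\begin{enumerate}
\item For each legality constraint, the projector onto its violation.
\item For each rule and each location, consider the window made of the rewritten sites and one more site on either side. Take each pair of patterns $p\to p'$ on this window that are related by the rule and satisfy all constraints inside the window. Include the term $(\ket p-\zeta\ket{p'})(\bra p-\zeta\bra{p'})$, where $\zeta=-1$ for a closing step and $\zeta=1$ otherwise.
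\item For each cell $v$, the projector onto the event that its last lock letter is a set containing a label that $v$ forbids.
\end{enumerate}
Every term acts on at most four consecutive sites, and every site meets $O(1)$ terms. Grouping sites and rescaling gives a lattice Hamiltonian, at the cost of constant factors.

Terms of the second kind connect legal strings only to legal strings. So $H$ is block diagonal, with one block for the illegal strings and one block for the legal strings with each assignment $a$. On the illegal block, $H\ge1$.

Fix $a$. A \emph{control state} $\omega$ lists the states of all clocks and locks, subject to every clock being idle or enabled. For a legal string, let $x$ be the sequence of labels obtained by running every clock backwards to idle. This is well defined, because clocks that are not idle cover disjoint cells. The map from legal strings to pairs $(\omega,x)$ is a bijection onto all such pairs. A step of a clock or lock leaves $x$ unchanged, except that the closing step of clock $e$ exchanges $x_e$ and $x_{e+1}$.

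Write a vector $\ket\psi$ in this block as a family of functions $\psi_\omega(x)$. Its energy $\bra\psi H\ket\psi$ is the sum of the following contributions:
\begin{itemize}
\item $\|\psi_\omega-\psi_{\omega'}\|^2$ for every step $\omega\to\omega'$ between control states that is not a closing step;
\item $\|S_e\psi_\omega+\psi_{\omega'}\|^2$ for every closing step $\omega\to\omega'$ of clock $e$;
\item $\|P_v\psi_\omega\|^2$ for every $v$ and every $\omega$ in which lock $v$ is at the full scan.
\end{itemize}
In the yes case, take $a$ and $f$ from Lemma~\ref{lem:labels} and set $\psi_\omega=f$ for all $\omega$. Every contribution vanishes.

\medskip\noindent\emph{The no case.}
Fix $e\in[\nu]$. Consider the clocks $e-1,e,e+1$ and the locks $e,e+1$, omitting any that do not exist. Divide the control states into classes according to the states of all other clocks and locks. A class $\mathcal C$ has at most $T^3(2w+1)^2=O(w^8)$ elements. Let $E_{\mathcal C}$ be the sum of the contributions of the steps inside $\mathcal C$, and of the terms $\|P_e\psi_\omega\|^2$ with $\omega\in\mathcal C$ and lock $e$ at the full scan.

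From any $\omega\in\mathcal C$ we can run the three clocks backwards to idle, without using a closing step. The two locks can then move freely. So $O(w^2)$ steps inside $\mathcal C$, none of them closing, lead to a state $\omega'$ in which lock $e$ is at the full scan. Each step changes $\psi_\omega$ by at most $\sqrt{E_{\mathcal C}}$ in norm, and $\|P_e\psi_{\omega'}\|\le\sqrt{E_{\mathcal C}}$. Hence
\[
\|P_e\psi_\omega\|\le O(w^2)\sqrt{E_{\mathcal C}} .
\]
If $e<\nu$, we can likewise reach a state $\omega''$ in which clock $e$ is idle and enabled. One turn of its cycle shows that $\|\psi_{\omega''}+S_e\psi_{\omega''}\|\le T\sqrt{E_{\mathcal C}}$. Hence also
\[
\|\psi_\omega+S_e\psi_\omega\|\le O(w^2)\sqrt{E_{\mathcal C}} .
\]
Square both bounds, and sum over $\omega\in\mathcal C$, over the classes, and over $e$. Each contribution to the energy occurs in at most three of the quantities $E_{\mathcal C}$. Therefore
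\[
\sum_\omega\en_a(\psi_\omega)\le O(w^{12})\,\bra\psi H\ket\psi .
\]
By Lemma~\ref{lem:labels}, the left side is at least $\frac\gamma{4\delta\nu}\|\psi\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{res:hard}]
Given a 3CNF formula with $m$ clauses, apply Fact~\ref{fact:pcp}. Then apply Lemma~\ref{lem:high} if $D\ge2$, and Lemma~\ref{lem:chain} if $D=1$. The ground energy per site is $0$ in the yes case. In the no case it is $\Omega(\nu^{-1/(D-1)})$ for $D\ge2$, and $\Omega(\nu^{-2}w^{-13})$ for $D=1$.

So there is a constant $C_0$ such that, for large $m$, accuracy $\epsilon=(m\log^{C_0}m)^{-1/\kappa}$ per site distinguishes the two cases. Take $C=C_0+1$. An algorithm with the stated running time would decide 3SAT in time $2^{O(m/\log m)}$, contrary to the hypothesis.
\end{proof}

\end{document}
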